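\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\el}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\rmx}{\rho_M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{A construction of stable naked singularities for self-gravitating wave maps in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $2+1$ dimensional Einstein equations, coupled to a $k$-equivariant wave map into a compact surface of revolution, are shown to have an open set of smooth asymptotically flat data that form naked singularities. Weak cosmic censorship therefore fails for this system in its symmetry class. The result holds for every $k\geq1$ and for every positive value of the gravitational constant at which data of degree $k$ exist. The solutions have the form $u(t,r)=Q(r/\lambda(t))+\mathcal{R}(t,r)$, where $Q$ is the static self-gravitating harmonic map, $\lambda(t)=o(T-t)$, and $\mathcal{R}$ tends to zero in the past light cone of the singularity.
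\end{abstract}

\section{Introduction}

This paper deals with wave maps $U$ from a $2+1$ dimensional spacetime $(M,\bg)$ into a surface of revolution $(N,\mathbf{h})$, in the case when the spacetime is curved by the map. The equations are
\begin{equation}\label{ewm}
\mathrm{Ric}(\bg)=\kappa\,U^*\mathbf{h},\qquad \mathrm{tr}_{\bg}\nabla dU=0,
\end{equation}
with $\kappa>0$ the gravitational constant. The metric is taken to be rotationally symmetric and the map $k$-equivariant. The system is invariant under scaling, and so is its conserved mass, which is the deficit angle at infinity.

Weak cosmic censorship, as formulated in \cite{Ch3}, asserts that generic asymptotically flat data have a development with complete future null infinity. There are no black holes in the present setting (see \cite{Ida}), so the question is whether singularities form. Andersson, Gudapati and Szeftel \cite{AGS} proved that they do not if the target satisfies the Grillakis condition, which excludes harmonic spheres. When $N$ is a sphere, \eqref{ewm} has static solutions of every size \cite{CG}. Speight and Strachan \cite{SpS} found that the geodesic approximation to their motion is incomplete, which suggests that they can collapse. No proof of singularity formation seems to have been known for any $\kappa>0$.

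It will be shown here (Theorem \ref{the-theorem}) that collapse occurs for an open set of smooth equivariant data whenever
\begin{equation}\label{coupling}
\kappa\,k\,\mathrm{Area}(N)<2\pi .
\end{equation}
If \eqref{coupling} fails, there are no asymptotically flat data of degree $k$ in the class considered. Taking the product with a line gives cylindrically symmetric naked singularities in $3+1$ dimensions, which are known not to occur in electrovacuum \cite{BCM}.

For comparison, the naked singularities of the spherically symmetric Einstein--scalar field system \cite{Ch1} and of the vacuum equations \cite{RSR,SR} in $3+1$ dimensions come from data of limited regularity. The former are unstable under rough perturbations \cite{Ch2} and stable in a H\"older class \cite{SZ,Zh}. Smooth examples exist for dust and perfect fluids \cite{Ch0,GHJ}. In $2+1$ dimensions, for a scalar field with negative cosmological constant, weak cosmic censorship holds in circular symmetry \cite{Ci}, and locally naked singularities occur on the threshold of collapse \cite{CC}. Unlike a scalar field, a wave map can blow up on a flat background. The point here is that gravity, at any admissible strength, neither stops the collapse nor hides it. Nothing is claimed about perturbations that break the symmetry.

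The approximate solution is modeled on the construction of Krieger, Schlag and T\u ataru \cite{KST} on flat space, in the form given to it by C\^arstea \cite{Ca} for surfaces of revolution. A harmonic map is rescaled by a function of time. Its error is removed by inverting the static linearized operator with zero Cauchy data at the origin. The remainder is then controlled by the spectral theory of that operator. In \cite{KST,Ca} the rate is prescribed and the remainder is found by integrating from the singular time. To obtain an open set of smooth data it is estimated here forwards in time. The Bogomolny variables and the energy at the level of second derivatives that are used for this are due to Rodnianski and Sterbenz \cite{RS} and to Rapha\"el and Rodnianski \cite{RR}, who proved stable blow up on flat space.

Section \ref{setup} contains the equations and the theorem. Gravity changes the decay of the harmonic map from $r^{-k}$ to $r^{-m}$ with $m>k$. As noticed in \cite{SpS}, the scaling mode is then square integrable even for $k=1$, where on flat space it is a resonance. Section \ref{ap-sol} corresponds to the first two steps of the iteration in \cite{Ca}. Only one correction is needed, and its solvability condition selects the rate.

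In sections \ref{pe-eq} and \ref{no-te} an equation for the remainder is derived. The terms of top order that come from the motion of the metric have a favorable sign during collapse. The other terms of critical size lie in a compact subset of $L^2$, and section \ref{av} shows that their effect averages out. This replaces the repulsivity estimates of \cite{RS,RR}. It uses only the absence of nonzero eigenvalues, which is why neither smallness of $\kappa$ nor any condition on the shape of $N$ is needed. The proof is completed in section \ref{end}. Appendix \ref{app} collects the facts about the linearized operator.

\section{Setup}\label{setup}

\subsection{The Manifold}

The target is a smooth sphere with metric $\mathbf{h}=d\rho^2+g(\rho)^2d\theta^2$, $0\leq\rho\leq\rmx$. Thus $g$ extends to a smooth function on $\R$ such that:
\begin{itemize}
\item[i)] $g$ is odd with respect to $0$ and to $\rmx$;
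\item[ii)] $g>0$ on $(0,\rmx)$;
\item[iii)] $g'(0)=1$ and $g'(\rmx)=-1$.
\end{itemize}
Let
\begin{equation}
\bar\mu(\rho)=1-\kappa k\int_0^\rho g,\qquad c=\bar\mu(\rmx)=\min\bar\mu .
\end{equation}
Condition \eqref{coupling} says that $c>0$. When it holds, set
\begin{equation}
m=k/c>1,\qquad \nu=\tfrac12\min(1,m-1).
\end{equation}

\subsection{The Equations}

The map is $U=(u(t,r),k\theta)$, and the metric is written as in \cite{AGS}:
\begin{equation}\label{metric}
\bg=-\ell^2dt^2+\mu^{-2}dr^2+r^2d\theta^2,\qquad \ell=\mu=1\text{ at }r=0.
\end{equation}
Let $e_0=\ell^{-1}\partial_t$, $e_1=\mu\partial_r$, and
\[
\Pi=e_0u,\quad \Phi=e_1u,\quad V=\frac{k^2g(u)^2}{r^2},\quad
\alpha=e_1\log\ell,\quad \gamma=-e_0\log\mu .
\]
Then $[e_0,e_1]=\alpha e_0-\gamma e_1$. With $g$ and $g'$ evaluated at $u$, \eqref{ewm} gives
\begin{gather}
e_1\mu=-\frac{\kappa r}{2}(\Phi^2+\Pi^2+V),\quad
\alpha=\frac{\kappa r}{2\mu}(\Phi^2+\Pi^2-V),\quad
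\gamma=\frac{\kappa r}{\mu}\Phi\Pi,\label{einstein}\\
e_0\Pi+\gamma\Pi=e_1\Phi+\Big(\alpha+\frac{\mu}{r}\Big)\Phi-\frac{k^2gg'}{r^2}.\label{wave}
\end{gather}
For given $(u,\Pi)$, the first equation in \eqref{einstein} is a linear ODE for $\mu^2$.

\begin{dfn}\label{data}
Asymptotically flat data of degree $k$ are pairs $(u,\Pi)$, each of them $r^k$ times a smooth function of $r^2$, such that $(u,\Pi)=(\rmx,0)$ for large $r$ and $\mu^2$ is everywhere positive. They are given the topology of $C_0^\infty$.
\end{dfn}

Such data are complete, and outside a compact set they describe a flat cone. They have a maximal globally hyperbolic development \cite{CBG}, which inherits the symmetry. Let $[0,T)$ be the largest interval for which \eqref{metric} describes a smooth solution on $[0,T)\times\R^2$. By \eqref{einstein}, $\mu$ decreases in $r$ to a constant $\mu_\infty>0$ that does not depend on $t$. Also $\mu\leq\ell\leq\mu^{-1}$, so the coordinate speed of light $\ell\mu$ lies in $[\mu_\infty^2,1]$.

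\begin{lem}\label{continuation}
If $T<\infty$, then $e=\Phi^2+\Pi^2+V$ is unbounded on $[0,T)\times\R^2$.
\end{lem}

\begin{proof}
Embed $N$ isometrically in Euclidean space and use Cartesian coordinates $x$. The inverse of the spatial metric is $\delta^{ij}-x^ij^j$, where $j=(1-\mu^2)x/r^2$. The constraints read
\[
\mathrm{div}\,j=\kappa e,\quad \mathrm{curl}\,j=0,\quad
\nabla\mu^2=-\kappa ex,\quad \nabla\log(\ell\mu)=-\kappa\mu^{-2}Vx,
\]
where $Vx=|\nabla U|^2x-(x\cdot\nabla U)\cdot\nabla U$. Moreover $\gamma=\kappa(x\cdot\nabla U)\cdot e_0U$. The wave map equation, written as a system for $(U,e_0U)$, does not contain $\partial_t\ell$.

Suppose $e$ is bounded, and work on a ball that contains its support for all $t<T$. Then $\gamma$ and the spatial gradients of the metric coefficients are bounded. By elliptic regularity and the Moser inequalities, the $H^s$ norms of these coefficients are at most $C_s(1+\|(\nabla U,e_0U)\|_{H^{s-1}})$. The usual $H^s$ energy inequality for the wave equation is therefore linear, and all Sobolev norms stay bounded. The solution has smooth limiting data at $t=T$ and can be continued, which is a contradiction.
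\end{proof}

Introduce the Bogomolny variable and the excess energy
\begin{equation}
\psi=\Phi-\frac{kg(u)}{r},\qquad \E(t,r)=\int_0^r(\psi^2+\Pi^2)\,d\omega,\qquad d\omega=\frac{r\,dr}{\mu}.
\end{equation}
The first equation in \eqref{einstein} integrates to
\begin{equation}\label{bog}
\mu=\bar\mu(u)-\frac{\kappa}{2}\E .
\end{equation}
So data as in Definition \ref{data} can exist only if \eqref{coupling} holds. It also follows that
\[
\delta^2=\E(t,\infty)
\]
is conserved. In terms of $z=(\psi,\Pi)$, equation \eqref{wave} and the commutator relation become
\begin{equation}\label{system}
e_0\psi=A\Pi+F_1,\qquad e_0\Pi=B\psi+F_2,
\end{equation}
where
\begin{gather}
A=e_1-\frac{W}{r},\qquad B=e_1+\frac{\mu+W}{r},\qquad W=kg'+\frac{\kappa k^2g^2}{\mu},\nonumber\\
F_1=\frac{\kappa}{2\mu}\big[-2kg\psi\Pi+r\Pi(\Pi^2-\psi^2)\big],\label{F}\\
F_2=\frac{\kappa}{2\mu}\big[kg(3\psi^2-\Pi^2)+r\psi(\psi^2-\Pi^2)\big].\nonumber
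\end{gather}
Both $\psi$ and $\Pi$ are smooth, vanish at $r=0$ and have bounded support. The formal adjoint of $A$ in $L^2(d\omega)$ is $-B$. Hence any $f=(f_1,f_2)$ that vanishes at $r=0$, decays at infinity and solves $e_0f=(Af_2,Bf_1)+G$ satisfies
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\int|f|^2d\omega=\int\ell\Big(f\cdot G+\frac{\gamma}{2}|f|^2-\alpha f_1f_2\Big)d\omega .
\end{equation}

\subsection{The Harmonic Map}

Setting $\psi=\Pi=0$ gives the static solution of \cite{CG}. It has $\ell=1$, $u=Q(R)$ and $\mu=\mu_0(R)=\bar\mu(Q(R))$, where
\begin{equation}\label{hm}
DQ=\frac{kg(Q)}{\bar\mu(Q)},\qquad Q(1)=\frac{\rmx}{2},\qquad D=R\partial_R .
\end{equation}
Let $Z=DQ$ and $w=D\log Z$. The right hand side of \eqref{hm} has simple zeros at $0$ and $\rmx$, with slopes $k$ and $-m$, and is odd with respect to both. This and a differentiation of \eqref{hm} give:

\begin{lem}\label{lemma-Q}
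\begin{itemize}
\item[i)] $Q$ increases from $0$ to $\rmx$, and $R^{-k}Q$ is a smooth function of $R^2$;
\item[ii)] $Z\asymp R^k$ for $R\leq1$, and $Z\asymp\rmx-Q\asymp R^{-m}$ for $R\geq1$;
\item[iii)] $w$ is bounded, and $Dw\to0$ as $R\to0$ and as $R\to\infty$;
\item[iv)] $D\log\mu_0=-\kappa Z^2$, and $W=\mu_0w$ on the static solution.
\end{itemize}
\end{lem}

The static versions of $A$ and $B$ are therefore
\begin{equation}
A_0=\frac{\mu_0}{R}(D-w),\qquad B_0=\frac{\mu_0}{R}(D+1+w).
\end{equation}
From now on $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2=L^2(R\,dR/\mu_0)$, and
\[
\|f\|_H=\|\partial_Rf\|+\|f/R\|.
\]
Note that $A_0Z=0$, and that $Z\in L^2\cap H$ because $m>1$.

\subsection{The Theorem}

Fix an outgoing null cone in the flat exterior, with affine generator $L$. Let $\underline{L}$ be the ingoing null normal to its circles with $\bg(L,\underline{L})=-2$. As in \cite{Ch3,RSR}, future null infinity is called incomplete if there are points of the cone, tending to infinity, from which the future geodesics with initial velocity $\underline{L}$ have uniformly bounded affine length.

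\begin{thm}\label{the-theorem}
Let $k\geq1$ and let $\kappa>0$ satisfy \eqref{coupling}. There is a nonempty open set of asymptotically flat data of degree $k$ for which $T<\infty$ and the following hold.
\begin{itemize}
\item[i)] There is a function $\lambda(t)>0$ such that, as $t\to T$,
\begin{equation}\label{rate}
\frac{\lambda(t)}{T-t}\to0,\qquad \frac{\lambda(t)}{T-t}\gtrsim|\log(T-t)|^{-1/\nu},
\end{equation}
\begin{equation}\label{profile}
\sup_{r\leq T-t}\Big(|u-Q(r/\lambda)|+|\mu-\mu_0(r/\lambda)|+|\ell-1|\Big)+\E(t,T-t)\to0 .
\end{equation}
\item[ii)] The scalar curvature blows up: $\lambda(t)^2\,\mathrm{Scal}(t,\lambda(t))\to2\kappa k^2g(\rmx/2)^2$.
\item[iii)] In the maximal future development there are no trapped circles, $r\to\infty$ along every outgoing radial null geodesic, and future null infinity is incomplete.
\end{itemize}
The data can be chosen with $\delta$ arbitrarily small.
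\end{thm}

\section{The Approximate Solution}\label{ap-sol}

\subsection{Step 0}

Let $R=r/\lambda(t)$, and suppose for the moment that $\lambda'=-b$ is a small constant. The first approximation is
\[
u=Q(R),\quad \mu=\mu_0(R),\quad \ell=1,\quad \psi=0,\quad \Pi=\frac{b}{\lambda}Z(R).
\]
It satisfies the first equation in \eqref{system} up to terms of order $b^3$. In the second one,
\begin{equation}
\partial_t\Pi=\frac{b^2}{\lambda^2}y(R),\qquad F_2=-\frac{b^2}{\lambda^2}\frac{\kappa}{2}Z^3,\qquad y=(1+D)Z=(1+w)Z .
\end{equation}
The error is thus $b^2\lambda^{-2}(y+\frac{\kappa}{2}Z^3)$.

\subsection{Step 1}

This error is removed by adding to $\psi$ a correction $b^2\lambda^{-1}P(R)$, where $P$ solves the static linearized equation and vanishes at the origin.

\begin{lem}\label{correction}
The solution of $B_0P=y+\frac{\kappa}{2}Z^3$ with $P(0)=0$ is $P=RZ/(2\mu_0)$. Moreover,
\begin{equation}\label{identities}
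\ip{y+\tfrac{\kappa}{2}Z^3}{Z}=0,\qquad A_0y=\frac{\mu_0Z\,Dw}{R}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lemma-Q}, $D\log P=1+w+\kappa Z^2$. So $B_0P=\frac12Z(2+2w+\kappa Z^2)$, as claimed. Since $ZB_0P\,R\,dR/\mu_0=d(RZP)$, the scalar product in \eqref{identities} equals the limit of $R^2Z^2/(2\mu_0)$ at infinity. This is zero because $m>1$. The last identity follows from $A_0Z=0$.
\end{proof}

If $\lambda''$ were not zero, the error would contain an additional multiple of $Z$ and the correction would grow like $R^{m-1}$. So the first identity in \eqref{identities} singles out $\lambda''=0$; it is used in Lemma \ref{modulation}. The second identity cancels the largest source term in Proposition \ref{eq-epsilon}.

The correction $P$ need not belong to $L^2$, but the acceleration $y$ which it produces does. For this reason the remainder will be measured at the level of time derivatives.

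\section{The Perturbed Equation}\label{pe-eq}

Consider an exact solution with small $\delta$. Fix $\zeta\in C_0^\infty(0,\infty)$ with $\ip{Z}{\zeta}=1$. Define $\lambda(t)$ and $b(t)$ by
\begin{equation}
u(t,\lambda)=\frac{\rmx}{2},\qquad b=\ip{\widehat\Pi}{\zeta},\qquad \widehat\Pi(t,R)=\lambda\Pi(t,\lambda R).
\end{equation}
Let $v=(X,Y)=e_0z$. The remainder and its size are
\begin{equation}
\epsilon=\Big(X,\;Y-\frac{b^2}{\lambda^2}y(r/\lambda)\Big),\qquad
I=\int|\epsilon|^2d\omega,\qquad \Gamma=\frac{\lambda I^{1/2}}{b^2}.
\end{equation}
The numbers $\delta$, $b$ and $\Gamma$ are scale invariant. \emph{Estimates at a fixed time will be written in units in which $\lambda=1$ at that time.} In these units let
\[
\tilde z=(\psi,\widetilde\Pi)=(\psi,\Pi-bZ),\qquad d=|u-Q|+|\mu-\mu_0|+|\ell-1| .
\]

\subsection{Estimates at a Fixed Time}

\begin{lem}\label{fixed}
Let $\delta$ be small and $h=\|\tilde z\|_H$. Then $|b|+\|\tilde z\|\lesssim\delta$, and
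\begin{gather}
d\lesssim\min\big(\delta,\,(b^2+h)(1+r)\big),\label{d}\\
\sup r|z|^2+\|F\|+\|X-A_0\widetilde\Pi\|+\|Y-B_0\psi\|\lesssim b^2+\delta h.\label{elliptic}
\end{gather}
\end{lem}

\begin{proof}
The first claim is the Cauchy--Schwarz inequality. By \eqref{bog} and \eqref{hm}, the difference $\phi=u-Q$ solves
\[
D\phi=w\phi+\oh\big(\phi^2+r|\psi|+\E\big),\qquad \phi(1)=0.
\]
If $r'$ lies between $1$ and $r$, then $Z(r)/Z(r')\lesssim e^{-|\log(r/r')|}$. Variation of constants and a continuity argument give
\[
|\phi(r)|\lesssim\|\psi\|_{L^2(0,1+r)}+\E(1+r).
\]
The same bound holds for $\mu-\mu_0$ by \eqref{bog}. It holds for $\log\ell$ because
\[
\alpha=\frac{\kappa}{\mu}\Big(kg\psi+\frac r2|z|^2\Big)
\]
and $\|g/r\|\lesssim1$ by \eqref{einstein}. Now $\sup|\tilde z|\lesssim h$. Hence $\|\psi\|_{L^2(0,r)}\lesssim\min(\delta,hr)$ and $\E(r)\lesssim\min(\delta^2,b^2+\delta hr)$, which proves \eqref{d}.

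Next, $r|\tilde z|^2\lesssim\|\tilde z\|\,\|\partial_r\tilde z\|\lesssim\delta h$ and $\||\tilde z|^2\|\lesssim\delta h$. Since $|F|\lesssim|z|^2+r|z|^3$, this bounds the first two terms in \eqref{elliptic}. For the other two use \eqref{system} and
\[
|(A-A_0)f|+|(B-B_0)f|\lesssim d\,(|\partial_rf|+|f|/r).
\]
Apply this to $\tilde z$ with the first bound in \eqref{d}. Apply it to $bZ$ with the second one, noting that $(1+r)Z/r\in L^2$.
\end{proof}

Fix $K\geq1$. A time interval will be called \emph{regular} if $\lambda$ is defined and continuous on it, $b>0$, and $\Gamma\leq K$. From here on constants may depend on $K$, and $\delta$ is small in terms of $K$.

On a regular interval $\|v\|\lesssim b^2$. Lemma \ref{coercive} and \eqref{elliptic} give $h\lesssim b^2+\delta h$. Therefore
\begin{equation}\label{basic}
\|\tilde z\|_H+\sup|\tilde z|+\sup r|z|^2+\|F\|\lesssim b^2,\qquad d\lesssim\min\big(\delta,b^2(1+r)\big).
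\end{equation}
In particular $dZ\lesssim b^2$, so that, uniformly in $r$,
\begin{equation}\label{pointwise}
\alpha=\oh(b^2),\qquad \gamma=\kappa bZ^2+\oh(b^2),\qquad F=\Big(0,-\frac{\kappa}{2}b^2Z^3\Big)+\oh(b^3).
\end{equation}

\subsection{The Parameters}

Define a slow time $\sigma$ by $d\sigma=b\,dt/\lambda$ and $\sigma(0)=0$.

\begin{lem}\label{modulation}
On a regular interval,
\begin{equation}\label{crude}
\lambda'=-b+\oh(b^2),\qquad |\lambda b'|\lesssim b^2,\qquad |\ip{\epsilon_2}{Z}|\lesssim b^{2+\nu}.
\end{equation}
If $0\leq\sigma_2-\sigma_1\leq1$, then
\begin{equation}\label{fine}
|b(\sigma_2)-b(\sigma_1)|\lesssim b(\sigma_1)^{1+\nu}.
\end{equation}
\end{lem}

\begin{proof}
At $r=1$, \eqref{basic} gives $u_r=Z(1)+\oh(b^2)$ and $u_t=bZ(1)+\oh(b^2)$. So $\lambda$ is smooth and the first estimate holds. Next, $\lambda\partial_t\widehat\Pi=\lambda'(1+D)\Pi+\ell Y$, that is
\begin{equation}\label{dPi}
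\lambda\partial_t\widehat\Pi=\epsilon_2+b(\lambda'+b)y+\lambda'(1+D)\widetilde\Pi+(\ell-1)Y .
\end{equation}
Pairing with $\zeta$ gives the second estimate.

For the third one write
\[
\epsilon_2=B_0\psi-b^2\big(y+\tfrac{\kappa}{2}Z^3\big)+(B-B_0)\psi+\big(F_2+\tfrac{\kappa}{2}b^2Z^3\big).
\]
The first term is orthogonal to $Z$ since $A_0Z=0$, and so is the second by \eqref{identities}. The last two terms are $\oh(b^2)$ in $L^2$. Let $S=b^{-1/2}$. The region $r>S$ then contributes $\oh(b^2S^{1-m})$ to their scalar product with $Z$. By \eqref{basic} and \eqref{pointwise}, the region $r<S$ contributes $\oh(b^3S)$. Both are $\oh(b^{2+\nu})$.

By \eqref{crude}, $b\asymp b(\sigma_1)$ on $[\sigma_1,\sigma_2]$. Freeze $S=b(\sigma_1)^{-1/2}$. Let $\chi\geq0$ be a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
\[
Z_S=\chi(R/S)Z,\qquad J=\ip{\widehat\Pi}{Z_S}/\ip{Z}{Z_S}.
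\]
Since $\|RZ_S\|\lesssim S$, it follows from \eqref{basic} that $J=b+\oh(b^2S)$. By \eqref{dPi},
\[
|\lambda J'|\lesssim|\ip{\epsilon_2}{Z}|+b^2S^{1-m}+b^3S\lesssim b^{2+\nu}.
\]
Integration with respect to $\sigma$ gives \eqref{fine}.
\end{proof}

\section{The Nonlinear Terms}\label{no-te}

Apply $e_0$ to \eqref{system}. With $M=e_0W+\gamma W=\mu\,e_0(W/\mu)$, the result is
\begin{equation}\label{commuted}
\begin{aligned}
e_0X&=AY+\alpha Y-\gamma X-\frac{M\Pi}{r}+\gamma F_1+e_0F_1,\\
e_0Y&=BX+\alpha X-\gamma Y+\frac{M\psi}{r}+\gamma F_2+e_0F_2 .
\end{aligned}
\end{equation}
Below, $\oh_2(s)$ denotes a function whose $L^2$ norm is $\lesssim s$.

\begin{pp}\label{eq-epsilon}
There is a compact set $\K\subset L^2\times L^2$, independent of the solution, such that on a regular interval
\begin{equation}\label{final}
e_0\epsilon=(A\epsilon_2,B\epsilon_1)-2\kappa bZ^2\epsilon+b^3\xi(t)+\oh_2(\delta b^3),\qquad \xi(t)\in\K .
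\end{equation}
\end{pp}

\begin{proof}
Recall that $b\lesssim\delta$, so terms $\oh_2(b^4)$ are acceptable. By \eqref{pointwise}, the terms $\alpha(Y,X)-\gamma v$ in \eqref{commuted} equal $-\kappa bZ^2v+\oh_2(b^4)$.

\textbf{The $F$ terms.} By \eqref{basic} and \eqref{pointwise},
\[
\gamma F=\big(0,-\tfrac12\kappa^2b^3Z^5\big)+\oh_2(b^4).
\]
In $e_0F$, the derivative of the factor $\mu^{-1}$ gives $\gamma F$ once more. The derivative of $g$ gives a cubic form in $z$ with coefficient $g'/\mu$. Since $\||\tilde z|^3\|\lesssim\delta b^4$, this form equals
\[
\Big(0,-\frac{\kappa kg'(Q)}{2\mu_0}b^3Z^3\Big)+\oh_2(b^4).
\]
By \eqref{F}, the derivatives of $\psi$ and $\Pi$ give
\[
-\frac{\kappa kg\Pi}{\mu}v+\oh\big((|\psi|+r|z|^2)|v|\big)=-\kappa bZ^2v+\oh_2(b^4).
\]

\textbf{The $M$ terms.} Since $e_0u=\Pi$ and $e_0\mu=-\kappa(kg+r\psi)\Pi$,
\[
M=M_0(u,\mu)\Pi+\oh(r|\psi\Pi|)
\]
for a smooth function $M_0$. The pair $(Q,\mu_0)$ satisfies the same two relations with $(e_0,\Pi,\psi)$ replaced by $(D,Z,0)$. Hence $M_0(Q,\mu_0)Z=\mu_0Dw$. Now use $dZ\lesssim b^2$, $\||\tilde z|^2/r\|\lesssim b^4$ and $\|\psi|z|^2\|\lesssim b^4$ to get
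\begin{equation}\label{Mterms}
\frac{M}{r}(-\Pi,\psi)=\Big(-b^2\frac{\mu_0Z\,Dw}{r},0\Big)+b\,\frac{\mu_0Dw}{r}\,(-2\widetilde\Pi,\psi)+\oh_2(b^4).
\end{equation}
In the variable $\log r$, the map $f\mapsto r^{-1}\mu_0(Dw)f$ from $H$ to $L^2$ is multiplication, from $H^1(\R)$ to $L^2(\R)$, by a function that tends to zero at both ends. It is therefore compact. By \eqref{basic}, the second term in \eqref{Mterms} is $b^3$ times an element of a fixed compact set.

\textbf{The correction.} Substitute $Y=\epsilon_2+b^2y$. By \eqref{basic} and \eqref{identities},
\[
A(b^2y)=b^2\frac{\mu_0Z\,Dw}{r}+\oh_2(b^4),
\]
and this cancels the first term in \eqref{Mterms}. The substitution also produces the term $-2\kappa b^3Z^2y$ and the time derivative
\[
e_0\big(b^2\lambda^{-2}y(r/\lambda)\big)=2bb'y-b^2\lambda'(2+D)y+\oh_2(\delta b^3).
\]
By \eqref{crude}, these are $b^3$ times bounded linear combinations of fixed $L^2$ functions, up to $\oh_2(\delta b^3)$.
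\end{proof}

Let $\hat\epsilon(t,R)=\lambda^2b^{-2}\epsilon(t,\lambda R)$, so that $\|\hat\epsilon\|\lesssim1$. Insert \eqref{final} into \eqref{energy}. The coefficient of $|\epsilon|^2$ is
\[
\frac{\gamma}{2}-2\kappa bZ^2=-\frac32\kappa bZ^2+\oh(b^2).
\]
Its main part is negative because $b>0$. Replacing $\ell\,d\omega$ by $r\,dr/\mu_0$ in the term with $\xi$ costs $\oh(\delta b^5)$. In the original units this gives
\begin{equation}\label{dI}
\frac{dI}{d\sigma}\leq\frac{b^4}{\lambda^2}\Big(2\sup_{\xi\in\K}|\ip{\hat\epsilon}{\xi}|+C\delta\Big).
\end{equation}

\section{The Averaging Estimate}\label{av}

The supremum in \eqref{dI} need not be small at any given time. However, waves cross the harmonic map in a time of order $\lambda$, while $\sigma$ changes by one only in a time of order $\lambda/b$.

\begin{pp}\label{averaging}
Let $\K\subset L^2\times L^2$ be compact and let $\eta>0$. If $\delta$ is small enough, then on every regular interval with $\sigma_2-\sigma_1\leq1$,
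\[
\int_{\sigma_1}^{\sigma_2}\sup_{\xi\in\K}|\ip{\hat\epsilon}{\xi}|\,d\sigma\leq\eta .
\]
\end{pp}

\begin{proof}
Let $\el(f_1,f_2)=(A_0f_2,B_0f_1)$ be the skew-adjoint operator of Lemma \ref{spectrum}. Cover $\K$ by finitely many small balls with centers in the domain of $\el$. By \eqref{crude}, $\ip{\hat\epsilon}{(0,Z)}=\oh(\delta^\nu)$. It is therefore enough to fix one $\xi$ in the domain, orthogonal to $(0,Z)$, and to show that $\int|\ip{\hat\epsilon}{\xi}|\,d\sigma$ tends to zero with $\delta$, uniformly over solutions and intervals.

Fix a large $\Theta$. Consider a window $[t_1,t_1+\Theta\lambda(t_1)]$ inside the interval, and normalize $t_1=0$, $\lambda(0)=1$. By \eqref{crude}, $\lambda$ and $b$ change on it by factors $1+\oh(\Theta\delta)$. For $0\leq\tau\leq\Theta$ let $\Xi(t)=e^{(t-\tau)\el}\xi$. This is bounded in $L^2\cap H$. By \eqref{final} and an integration by parts,
\[
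\frac{d}{dt}\int\epsilon\cdot\Xi\,d\omega=\int\epsilon\cdot\Big(\el\Xi-\big(A(\ell\Xi_2),B(\ell\Xi_1)\big)\Big)d\omega+\oh(b^3).
\]
The operators $\ell A-A_0$ and $\ell B-B_0$ have norm $\oh(\Theta\delta)$ from $H$ to $L^2$, and $e_1\ell=\oh(b^2)$. So the right hand side is $\oh(\Theta\delta b^2)$. Integrate from $0$ to $\tau$ and use the strong continuity of dilations on $L^2$. This gives
\[
\ip{\hat\epsilon(\tau)}{\xi}=\ip{\hat\epsilon(0)}{e^{-\tau\el}\xi}+o(1)\quad\text{as }\delta\to0,
\]
uniformly for $\tau\leq\Theta$. By Lemma \ref{rage}, the mean of $|\ip{\hat\epsilon}{\xi}|$ over the window is as small as desired, if first $\Theta$ is taken large and then $\delta$ small. The same holds for the mean with respect to $\sigma$.

The interval $[\sigma_1,\sigma_2]$ is a union of consecutive windows and one last piece of length $\oh(\Theta\delta)$. Summing over these pieces proves the claim.
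\end{proof}

\section{The Conclusion of the Argument}\label{end}

\subsection{The Data}

For small $b>0$ take
\[
u=\rmx-(\rmx-Q(r))\chi(br),\qquad \Pi=bZ(r)\chi(br).
\]
Then $\lambda=1$, and $b$ agrees with the parameter of section \ref{pe-eq}. The linear ODE for $\mu^2$ gives
\[
|\mu-\mu_0|+|D(\mu-\mu_0)|\lesssim b^2\min(1,r^2),
\]
so these are data in the sense of Definition \ref{data}. For $r\leq1/b$, $\psi=(\mu-\mu_0)Z/r$. For $1/b\leq r\leq2/b$, $|\psi|+|D\psi|\lesssim b^{m+1}$, and $\psi$ vanishes for larger $r$. Hence $\delta\lesssim b$ and $\|\tilde z\|_H\lesssim b^2$. By \eqref{elliptic}, $\Gamma\leq C_0$, with $C_0$ independent of $b$.

Fix $K=3C_0+1$, and then a small $\delta_0$. Consider the data for which $u$ crosses $\rmx/2$ transversally at some $\lambda$, and
\begin{equation}\label{open}
\delta<\delta_0,\qquad b>0,\qquad \Gamma<K/3 .
\end{equation}
These quantities depend continuously on the data, so the set is open. By the example it is not empty. It remains to prove i)--iii) for every member of this set.

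\subsection{The Bootstrap}

On a regular interval $d\log\lambda/d\sigma=-1+\oh(\delta)$. For $0\leq\sigma_2-\sigma_1\leq1$, the estimates \eqref{fine} and \eqref{dI} and Proposition \ref{averaging} give
\[
\Gamma(\sigma_2)^2\leq(1+C\delta^\nu)e^{-2(\sigma_2-\sigma_1)}\Gamma(\sigma_1)^2+C(\eta+\delta).
\]
Choose $\eta$ small and then $\delta_0$ small. By induction $\Gamma\leq K/3$ at integer values of $\sigma$, and $\Gamma\leq K/2$ in between.

On a compact subinterval of $[0,T)$ the solution is smooth, so $\lambda$ is bounded below. Then $\sigma$ is bounded and, by \eqref{crude}, $b$ is bounded below. The crossing at $r=\lambda$ stays transversal. It follows that all of $[0,T)$ is regular.

By \eqref{fine}, $b^{-\nu}$ grows by at most a constant when $\sigma$ increases by one. Thus
\begin{equation}\label{lower}
b\gtrsim\big(b(0)^{-\nu}+\sigma\big)^{-1/\nu}.
\end{equation}
Since $\lambda$ decays exponentially in $\sigma$, $T=\int\lambda b^{-1}d\sigma$ is finite.

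\begin{lem}
As $t\to T$, $\sigma\to\infty$ and $\lambda\to0$.
\end{lem}

\begin{proof}
Suppose not. Then $z$ is bounded in $H$ and in $L^\infty$, $v$ is bounded in $L^2$, and both are supported in a fixed ball. Apart from $(AY,BX)$, the right hand side of \eqref{commuted} has the form
\[
G_1v+G_2z+r^{-1}G_3z,
\]
with $G_i$ smooth functions of $(r,u,\mu,z)$. It is therefore bounded in $L^2$, and Lemma \ref{coercive} gives $\|v\|_H\lesssim1+\|e_0v\|$.

Apply $e_0$ once more. Then $f=e_0v$ solves $e_0f=(Af_2,Bf_1)+G$ with
\[
|G|\lesssim|f|+|\partial_rv|+|v|^2+(|v|+|z|)/r,\qquad \|G\|\lesssim1+\|f\|.
\]
By \eqref{energy} and Gronwall's inequality $\|f\|$ is bounded. So $v$ is bounded pointwise, and so is $B\psi$.

There is an $r_0>0$ such that $u$ is small and $\mu+W>0$ for $r\leq r_0$. In this region $|\psi|\lesssim r$, and hence
\[
ru_r=\frac{k}{\mu}g(u)+\oh(r^2),\qquad \frac{k}{\mu}\geq1.
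\]
Integrating inwards from $r_0$ and using $g(u)/u\geq2/3$ gives $|u|\lesssim r^{2/3}$. Then $g(u)=u+\oh(r^2)$, and a second integration gives $|u|\lesssim r$. So $\Phi^2+\Pi^2+V$ is bounded, which contradicts Lemma \ref{continuation}.
\end{proof}

Over a unit interval of $\sigma$, $b$ changes by a factor $1+\oh(\delta^\nu)$. Therefore
\begin{equation}\label{Tt}
T-t=\int_\sigma^\infty\frac{\lambda}{b}\,d\sigma'\asymp\frac{\lambda}{b}.
\end{equation}
Together with \eqref{lower} this gives the lower bound in \eqref{rate}. By \eqref{ewm}, $\mathrm{Scal}=\kappa(\Phi^2+V-\Pi^2)$. So \eqref{basic} gives
\begin{equation}\label{scal}
\lambda^2\,\mathrm{Scal}(t,\lambda)=2\kappa k^2g(\rmx/2)^2+\oh(b^2).
\end{equation}

\subsection{Null Infinity}

The argument here follows the usual treatment of spherical symmetry (see \cite{Da}). The quotient $\mathcal{Q}$ of the maximal future development by rotations has null coordinates $(p,q)$, with $q=-p=r$ on the initial line and $p=q$ on the axis. It is a relatively open subset of $\{q\geq|p|\}$ that contains the past of each of its points. With $\bg=-\Omega^2dp\,dq+r^2d\theta^2$ and $\mu^2=-4\Omega^{-2}r_pr_q$, \eqref{ewm} gives
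\begin{gather}
r_{pq}=\frac{\kappa}{4}\Omega^2rV\geq0,\qquad \partial_p(\Omega^{-2}r_p)\leq0,\qquad \partial_q(\Omega^{-2}r_q)\leq0,\label{null-1}\\
u_{pq}+\frac{r_pu_q+r_qu_p}{2r}=-\frac{k^2\Omega^2gg'}{4r^2},\qquad
(\log\Omega)_{pq}=-\frac{\kappa}{2}u_pu_q-\frac{\kappa}{8}\Omega^2V.\label{null-2}
\end{gather}
Integrating \eqref{null-1} in $p$ from the initial line shows that $r_p<0<r_q$ everywhere. So there are no trapped circles.

Let $p_*\leq T$ be the limit of $p$ on the axis as $t\to T$. By \eqref{Tt}, $\lambda\lesssim\delta(T-t)$, so the curve $r=\lambda(t)$ lies in $\{q<p_*\}$. A point of $\mathcal{Q}$ with $p\geq p_*$ would have this curve in its past, which is compact. This contradicts \eqref{scal}. Hence $\mathcal{Q}\subset\{p<p_*\}$.

In fact $\mathcal{Q}$ contains every point with $p<p_*$ and $q\geq|p|$. Otherwise take a missing point with least $p+q$. It lies neither on the axis nor on the initial line, so it is the future vertex of a small characteristic rectangle that is otherwise contained in $\mathcal{Q}$. On this rectangle $r$ lies between positive constants, by monotonicity. The first inequality in \eqref{null-1} bounds $|r_p|$, the second then bounds $\Omega$, and the equation for $r_{pq}$ bounds $r_q$. The first equation in \eqref{null-2} is now linear in $(u_p,u_q)$ with bounded coefficients, so these are bounded. The second bounds $\log\Omega$ and its gradient. The solution of this semilinear system therefore extends to the vertex, which contradicts maximality.

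Let the data be trivial for $r\geq r_1$, and put $p_0=-r_1$, $q_0=\max(r_1,p_*)$. The region $p\leq p_0$ is flat. For $p_0\leq p<p_*$ and $q\geq q_0$, the inequality $r_{pq}\geq0$ gives
\begin{equation}\label{drop}
r(p_0,q)-r(p,q)\leq r(p_0,q_0)-r(p,q_0)\leq r(p_0,q_0).
\end{equation}
So $r\to\infty$ on every outgoing ray. On the cone $p=p_0$ normalize $Lr=1$, so that $\underline{L}r=-\mu_\infty^2$. By \eqref{null-1}, the affine derivative of $r$ stays at most $-\mu_\infty^2$ along each ingoing geodesic. By \eqref{drop}, the affine length of the geodesic is at most $\mu_\infty^{-2}r(p_0,q_0)$, for every $q\geq q_0$. This proves iii).

\subsection{The Rate}

The last step adapts the argument of \cite{CTZ,STZ} that excludes concentration of energy at the self-similar scale.

\begin{lem}
As $t\to T$, $b\to0$.
\end{lem}

\begin{proof}
Reparametrize the null coordinates so that $p=q=t-T$ on the axis. The past cone of the singularity becomes $p\leq q\leq0$. On the axis $r_q=-r_p=1/2$. Comparison with these values by \eqref{null-1} shows that $|r_p|$ and $r_q$ lie in $[\mu^2/2,1/2]$. In particular $r\asymp q-p$.

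In the cone $r\leq T-t$, so \eqref{basic} and \eqref{Tt} give $r|z|\lesssim b\lesssim1$. Let $f_\pm=r^{1/2}(\psi\pm\Pi)$. By \eqref{system} and \eqref{F},
\[
(e_0\mp e_1)f_\pm=\pm\frac{f_\mp}{r}\Big[W+\frac{\mu}{2}+\frac{\kappa}{2\mu}\big(kgr(3\psi\pm\Pi)+r^2(\psi^2-\Pi^2)\big)\Big].
\]
Consequently
\begin{equation}\label{transport}
|f_\pm|\lesssim r^{-1/2},\qquad |\partial_pf_+|\lesssim|f_-|/r,\qquad |\partial_qf_-|\lesssim|f_+|/r .
\end{equation}
By \eqref{einstein} and \eqref{bog}, $(e_0-e_1)\E=-f_-^2$. Hence $\int f_-(p,0)^2dp$ converges at $p=0$.

Fix $\vartheta_0<1$. For $\vartheta\leq\vartheta_0$ define the bounded increasing function
\[
\mathcal{F}(\vartheta)=\limsup_{p\to0}\ \sup_{|q|\leq\vartheta|p|}|p|^{1/2}|f_+(p,q)| .
\]
In this region $r\asymp|p|$. For $\Lambda>1$, two integrations of \eqref{transport} give
\[
|f_+(p,q)|\lesssim|\Lambda p|^{-1/2}+\int_{\Lambda p}^p\frac{|f_-(p',0)|}{|p'|}dp'
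+\int_{\Lambda p}^p\int_q^0\frac{|f_+(p',q')|}{|p'|^2}dq'dp' .
\]
Multiply by $|p|^{1/2}$ and let $p\to0$. The middle term tends to zero by the Cauchy--Schwarz inequality, and there remains
\[
\mathcal{F}(\vartheta)\lesssim\Lambda^{-1/2}+\int_0^\vartheta\mathcal{F}.
\]
Letting $\Lambda\to\infty$ and using Gronwall's inequality gives $\mathcal{F}=0$ on $[0,1)$.

Suppose now that $b(t_n)\geq b_1>0$ along a sequence $t_n\to T$. By \eqref{Tt}, the points $(t_n,\lambda(t_n))$ lie in a region $|q|\leq\vartheta|p|$ with $\vartheta<1$. So $r(\psi+\Pi)\to0$ along them. But at these points $r(\psi+\Pi)=bZ(1)+\oh(b^2)$, which is a contradiction.
\end{proof}

By \eqref{Tt}, $\lambda/(T-t)\to0$. For $r\leq T-t$ one has $r/\lambda\lesssim1/b$, so \eqref{basic} gives $d\lesssim b$ and $\E(t,T-t)\lesssim b^2$. This proves \eqref{profile}. Statement ii) follows from \eqref{scal}, and Theorem \ref{the-theorem} is proved.

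\appendix

\section{An Analysis of the Linearized Operator}\label{app}

\begin{lem}\label{coercive}
For $f\in H$,
\[
\sup|f|\lesssim\|f\|_H,\qquad \|f-\ip{f}{\zeta}Z\|_H\lesssim\|A_0f\|,\qquad \|f\|_H\lesssim\|B_0f\| .
\]
\end{lem}

\begin{proof}
In the variable $x=\log R$ the space $H$ is $H^1(\R)$, which gives the first bound. The norms of $A_0f$ and $B_0f$ are comparable to the $L^2(dx)$ norms of $G_A=f_x-wf$ and $G_B=f_x+(1+w)f$.

Up to a multiple of $Z$, $f$ equals $Z\int_0^xG_A/Z\,dx'$. By Lemma \ref{lemma-Q} the kernel of this integral is $\oh(e^{-|x-x'|})$, and Young's inequality gives the second bound.

The function $RZf$ vanishes at both ends, so
\[
RZf=\int_{-\infty}^xRZG_B\,dx'=-\int_x^\infty RZG_B\,dx' .
\]
Use the first formula for $x\leq0$ and the second for $x\geq0$. The resulting kernels are $\oh(e^{-(k+1)|x-x'|})$ and $\oh(e^{-(m-1)|x-x'|})$. Since $m>1$, the third bound follows.
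\end{proof}

\begin{lem}\label{spectrum}
The operator $\el(f_1,f_2)=(A_0f_2,B_0f_1)$, with domain $(L^2\cap H)^2$, is skew-adjoint on $L^2\times L^2$. Its kernel is spanned by $(0,Z)$, and it has no other eigenvalues.
\end{lem}

\begin{proof}
After multiplication by $R^{1/2}$ and passage to the arclength $s=\int dR/\mu_0$, $i\el$ is a Dirac operator on a half-line. Such an operator is in the limit point case at infinity (see \cite{We}). The solutions of $\el f=0$ are spanned by $(0,Z)$ and $(1/(RZ),0)$. The second is not square integrable near zero, so the limit point case holds there too. By Weyl's alternative, $\el$ is essentially skew-adjoint on $C_0^\infty(0,\infty)^2$. By Lemma \ref{coercive}, the graph norm is equivalent to the norm of $(L^2\cap H)^2$. This identifies the domain and the kernel.

If $\el f=i\beta f$ with $\beta\neq0$, then $\phi=R^{1/2}f_2$ solves $-\phi_{ss}+\mathcal{V}\phi=\beta^2\phi$, where $\mathcal{V}=\oh(s^{-2})$ at infinity. For a nonzero solution, the logarithmic derivative of $|\phi_s|^2+\beta^2|\phi|^2$ is integrable at infinity. This quantity therefore has a positive limit, and $f$ is not in the domain.
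\end{proof}

The last lemma is a form of the RAGE theorem (see \cite{ReS}).

\begin{lem}\label{rage}
If $\xi$ is orthogonal to $(0,Z)$, then
\[
\lim_{\Theta\to\infty}\ \sup_{\|f\|\leq1}\frac1\Theta\int_0^\Theta|\ip{f}{e^{-\tau\el}\xi}|^2d\tau=0 .
\]
\end{lem}

\begin{proof}
The supremum is the norm of the operator $\Theta^{-1}\int_0^\Theta e^{-\tau\el}\xi\otimes e^{-\tau\el}\xi\,d\tau$. The square of its Hilbert--Schmidt norm is at most
\[
\frac1\Theta\int_{-\Theta}^\Theta|\ip{e^{\tau\el}\xi}{\xi}|^2d\tau .
\]
By Lemma \ref{spectrum} the spectral measure of $\xi$ has no atoms. By Wiener's theorem, the mean square of its Fourier transform tends to zero.
\end{proof}

\end{document}
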